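# Pattern Counting in Hereditary Graph Classes: Universal Hard Patterns and Complexity Dichotomies

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask which classes of host graphs allow the copies of a small pattern to be counted efficiently. For host classes closed under subgraphs, such as degenerate graphs, the answer is known. We give it for all classes closed under *induced* subgraphs. Our contributions are:

- We show that a single problem decides the question. On a hereditary class, either counting every pattern is fixed-parameter tractable, or counting $k$-matchings is already #W[1]-hard. The dividing line is monadic dependence. In the hard case, counting any $m$-edge pattern in an arbitrary graph reduces to counting $O(m)$-matchings inside the class. Paths, cycles and trees are hard on exactly the same classes. For all monotone pattern classes and all hereditary host classes, we obtain complete dichotomies for counting subgraphs and homomorphisms.
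- We introduce *connectors*, signed combinations of hosts that cancel everything except one prescribed sparse structure. They let us use the homomorphism basis in classes where one can neither delete edges nor take tensor products.
- As a separate and simpler result, we show that induced $k$-matchings in degenerate graphs can be counted approximately in almost linear time. This answers a question of Bressan and Roth.

## 1 Extended Abstract

We study three problems. The input is a pattern $H$ from a class $\mathcal H$ and a host $G$ from a class $\mathcal G$, and the parameter is $k=|V(H)|$.

- $\#\mathrm{Sub}(\mathcal H\to\mathcal G)$ asks for the number $\mathrm{sub}(H,G)$ of subgraphs of $G$ isomorphic to $H$.
- $\#\mathrm{IndSub}(\mathcal H\to\mathcal G)$ asks for the number of induced such subgraphs.
- $\#\mathrm{Hom}(\mathcal H\to\mathcal G)$ asks for the number $\hom(H,G)$ of homomorphisms from $H$ to $G$.

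We write $\#\mathrm{Match}(\mathcal G)$ for the first problem when $\mathcal H$ consists of all matchings.

With unrestricted hosts, few pattern classes are fixed-parameter tractable (FPT) [9, 10]. Restricting the hosts helps. Bressan and Roth [4] determined which subgraphs can be counted efficiently in degenerate graphs, and found matchings to be the minimal hard family. Together with Goldberg and Meeks [3], they then asked which *host* classes make counting easy. They answered this for *monotone* classes, that is, classes closed under subgraphs.

A monotone class with arbitrarily large cliques contains every graph. That answer therefore says nothing about interval graphs, permutation graphs, or most other classical graph classes. These classes are only *hereditary*, that is, closed under induced subgraphs. In this work we settle the hereditary case.

Section 1.1 reviews earlier work and Section 1.2 states our results. Sections 1.3 and 1.4 outline the proofs, and Section 1.5 lists what remains open.

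### 1.1 Related work

For upper bounds, all three problems are FPT on nowhere dense classes [19]. The dense counterpart of nowhere denseness is *monadic dependence* [1]. A class is monadically dependent if no fixed first-order formula can encode all graphs in its vertex-coloured members. Otherwise we call it *independent*. Nowhere dense classes and classes of bounded twin-width [2] are monadically dependent. Very recently, such classes were shown to have efficiently computable decompositions of small merge-width [12], and first-order model checking was shown to be FPT on them [14]. Our upper bound for exact counting rests on [12].

For lower bounds, Flum and Grohe [16] proved that counting paths and cycles is #W[1]-hard, and Curticapean [6] did the same for matchings. Hardness for matchings was later extended to bipartite graphs [9], line graphs [8], degenerate graphs [4], and every monotone somewhere dense class [3]. The last result is the closest to ours. Its proof uses edge colours and coloured tensor products, which a hereditary class need not admit.

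Dreier, Mählmann and Toruńczyk [13] described the induced subgraphs that an independent class must contain. They deduced that first-order model checking is hard on every hereditary independent class. We use their description. Their reduction, however, chooses its formulas to suit the class, and it does not give hardness for a prescribed family of uncoloured patterns.

### 1.2 Our Results

Table 1 summarises the classifications. We write $\mathrm{vc}$, $\mathrm{imn}$ and $\mathrm{tw}$ for the vertex cover number, the induced matching number and the treewidth.

| Problem | Our results: hereditary $\mathcal G$ | Known [3]: monotone $\mathcal G$ |
|---|---|---|
| $\#\mathrm{Match}$ | monadically dependent | nowhere dense |
| $\#\mathrm{Sub}$, $\mathcal H$ hereditary, $\mathrm{imn}$ unbounded | monadically dependent | nowhere dense |
| $\#\mathrm{Sub}$, $\mathcal H$ monotone | monadically dependent, or $\mathrm{vc}(\mathcal H)$ bounded | nowhere dense, or $\mathrm{vc}(\mathcal H)$ bounded |
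| $\#\mathrm{Hom}$, $\mathcal H$ monotone | monadically dependent, or $\mathrm{tw}(\mathcal H)$ bounded | nowhere dense, or $\mathrm{tw}(\mathcal H)$ bounded |

*Table 1: Conditions for fixed-parameter tractability. When the condition fails, the problem is #W[1]-hard.*

#### 1.2.1 Counting Matchings: Monadic Dependence

Our main result is the following.

**Theorem 1.** *Let $\mathcal G$ be a hereditary class. If $\mathcal G$ is monadically dependent, then $\#\mathrm{Sub}$, $\#\mathrm{IndSub}$ and $\#\mathrm{Hom}$ are FPT on $\mathcal G$, for all patterns. Otherwise $\#\mathrm{Match}(\mathcal G)$ is #W[1]-hard.*

Under standard assumptions, then, a hereditary class that allows us to count matchings allows us to count everything. By [13, 14], these are also exactly the classes with tractable first-order model checking. The contribution lies in the lower bound, which has a fine-grained form needing no hypothesis. Let $|G|=|V(G)|+|E(G)|$.

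**Theorem 2.** *For every hereditary independent class $\mathcal G$ there are a constant $c$ and a computable function $f$ with the following property. Given any graph $H$ with $m$ edges and any graph $G$, one can compute $\hom(H,G)$ and $\mathrm{sub}(H,G)$ in time $f(H)|G|^2$ using at most $f(H)$ oracle queries. Each query asks for the number of matchings of a given size, at most $cm$, in a graph of $\mathcal G$ with at most $f(H)|G|$ vertices.*

Suppose, for instance, that $k$-matchings can be counted in $\mathcal G$ with exponent $e(k)\ge2$, where $e$ is nondecreasing. Then all $m$-edge patterns can be counted in all graphs with exponent $e(cm)$.

Matchings are not the only family that is hard on every independent class.

**Theorem 3.** *On every hereditary independent class, the following problems are #W[1]-hard when parameterized by $k$:*

1. *counting paths with $k$ edges;*
2. *counting cycles with $k$ edges;*
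3. *counting trees with $k$ edges;*
4. *given also $m$, counting the $k$-vertex induced subgraphs with exactly $m$ edges.*

We are not aware of earlier proofs of the following special cases. The complexity of counting perfect matchings in interval graphs was left open in [20].

**Corollary 4.** *Counting $k$-matchings, $k$-paths and $k$-cycles is #W[1]-hard on interval graphs, on permutation graphs, and on convex bipartite graphs. Unless $\mathrm{FPT}=\#\mathrm W[1]$, perfect matchings cannot be counted in polynomial time in interval graphs or in permutation graphs.*

#### 1.2.2 Counting Subgraphs: The Induced Matching Number

The parameter that governs degenerate hosts in [4] also governs hereditary hosts.

**Theorem 5.** *Let $\mathcal H$ and $\mathcal G$ be hereditary, and suppose that $\mathcal H$ has unbounded induced matching number. Then $\#\mathrm{Sub}(\mathcal H\to\mathcal G)$ is FPT if $\mathcal G$ is monadically dependent, and #W[1]-hard otherwise.*

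For monotone $\mathcal H$ this is a full classification. Such a class either contains all matchings or has bounded vertex cover number, and in the second case counting takes polynomial time [9].

**Remark.** Neither hypothesis on $\mathcal H$ can be dropped. If $\mathrm{imn}$ is bounded, the problem is FPT on the independent class of 2-degenerate graphs [4]. Disjoint unions of claws have unbounded $\mathrm{imn}$ but do not form a hereditary class. They are easy to count in induced subgraphs of 2-subdivisions, where claws with distinct centres are automatically disjoint.

#### 1.2.3 Counting Homomorphisms: Treewidth

**Theorem 6.** *Let $\mathcal H$ be a computable monotone class and let $\mathcal G$ be hereditary. If $\mathcal H$ has bounded treewidth or $\mathcal G$ is monadically dependent, then $\#\mathrm{Hom}(\mathcal H\to\mathcal G)$ is FPT. Otherwise it is #W[1]-hard.*

#### 1.2.4 Approximate Counting

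Bressan and Roth [4] asked whether induced $k$-matchings in $d$-degenerate graphs admit a fixed-parameter approximation scheme. They do. Below, $\tau_1(H)$ is the dag treewidth used in [4], which equals 1 for matchings.

**Theorem 7.** *The number of induced copies of a $k$-vertex graph $H$ in an $n$-vertex $d$-degenerate graph can be approximated within a factor $1\pm\varepsilon$, with probability at least $2/3$, in time $f(k,d)\,\varepsilon^{-2}n^{\tau_1(H)+o(1)}$.*

### 1.3 Overview of our Techniques: Upper Bounds

A merge sequence writes the adjacency matrix, at each step, as a block-constant matrix plus a locally sparse correction. We count connected patterns in the correction and update these counts along the sequence. This is a short dynamic program in the style of [2, 15], and the real work is done by [12]. Theorem 7 combines the algorithms of [4] with random separation [5].

### 1.4 Overview of our Techniques: Lower Bounds

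Subgraph counts are linear combinations of homomorphism counts [7, 17], and one would like to isolate a hard term. In a hereditary class, the hosts come with many edges that we cannot delete. We circumvent this in two steps.

**Connectors.** We build a family of hosts on a common vertex set. They differ only in where their vertices sit inside one of the unavoidable graphs of [13]. A signed sum over this family cancels every homomorphism that spends fewer than $m$ edges on the differences between the hosts. If the pattern has only $m$ edges, none is left for the unwanted part of the host, which therefore becomes invisible. This plays the role of inclusion–exclusion over edge colours in [9].

**Removing split vertices.** The surviving terms are the desired pattern, some local rewirings of it, and versions in which vertices are split. The last are the *fractures* of [22, 3]. We remove them by interpolating over blow-ups of the input instance. The rewirings all count the same objects and have the same number of vertices. By an observation of [7] their coefficients have the same sign, so they cannot cancel.

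### 1.5 Conclusions and Open Questions

We have determined the hereditary host classes on which patterns can be counted, and classified subgraph and homomorphism counting for monotone pattern classes. We do not classify hereditary pattern classes with bounded $\mathrm{imn}$ and unbounded $\mathrm{vc}$, nor $\#\mathrm{IndSub}$ for restricted patterns. Both contain the following problem, for which monadic dependence is not the criterion, as interval graphs show.

**Open Problem.** On which hereditary classes is counting $k$-cliques FPT?

Our reduction makes exponentially many queries in $k$, which leaves a second question.

**Open Problem.** Is counting all matchings #P-hard on every hereditary independent class?

## 2 Preliminaries

**Graphs and homomorphisms.** Graphs are finite and simple. The *$r$-subdivision* $Q^r$ arises from $Q$ by replacing each edge by a path with $r$ internal vertices. A *quotient* of $H$ arises by partitioning $V(H)$ into independent sets, contracting each set, and merging parallel edges. We write $[P]$ for the indicator of a statement $P$.

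A *motif parameter* is a function $\Phi=\sum_F a(F)\hom(F,\cdot)$. Here $F$ ranges over isomorphism classes of graphs, and $a$ is rational-valued with finite support.

**Fact 8** ([17], [7]). *The function $\mathrm{sub}(H,\cdot)$ is a motif parameter with computable coefficients. The coefficient of $F$ is nonzero exactly when $F$ is a quotient of $H$, and then it has sign $(-1)^{|V(H)|-|V(F)|}$. The number of induced copies of $H$ is also a motif parameter with computable coefficients, supported on graphs with at most $|V(H)|$ vertices.*

A *$Q$-instance* $B$ consists of a finite set $X_v$ for each $v\in V(Q)$ and a relation $R_e\subseteq X_u\times X_w$ for each edge $e=uw$. Its size $|B|$ is the total size of these sets and relations. We write $\mathrm{cp}(Q,B)$ for the number of ways to choose one element of each $X_v$ so that all relations hold. These choices are the colour-prescribed homomorphisms of [4].

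**Fact 9.** *Given $H$ and $G$, one can construct in time $O(|H||G|)$ an $H^1$-instance $B$ with $\mathrm{cp}(H^1,B)=\hom(H,G)$.*

*Proof.* Give each vertex of $H$ the set $V(G)$. Give each subdivision vertex the set of ordered pairs of adjacent vertices of $G$, and let its two relations be the two projections. ∎

**Parameterized complexity.** A problem is FPT if it can be solved in time $f(k)|G|^{O(1)}$. For an arbitrary host class, $f$ depends on the class and need not be computable. A problem is #W[1]-hard if counting $k$-cliques reduces to it by a parameterized Turing reduction.

**Theorem 10** ([10]; see [4, Section 2]). *Let $\mathcal Q$ be a computable class of unbounded treewidth. Computing $\mathrm{cp}(Q,B)$ for $Q\in\mathcal Q$ is #W[1]-hard, with parameter $|Q|$.*

**The obstructions to monadic dependence.** Let $r\ge1$. An *$r$-crossing of order $n$* has *roots* $a_1,\dots,a_n,b_1,\dots,b_n$ and disjoint $r$-vertex paths $\pi_{ij}$, for $1\le i,j\le n$. We call $i$ the *row* and $j$ the *column* of $\pi_{ij}$. There are three kinds of crossing, which differ in their remaining edges.

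- In the *star crossing*, $a_i$ is adjacent to the first vertex of each path in row $i$. Likewise $b_j$ is adjacent to the last vertex of each path in column $j$.
- The *clique crossing* is the star crossing with the neighbourhood of each root made into a clique.
- In the *half-graph crossing*, $a_i$ is adjacent to the first vertex of each path in a row $i'\ge i$. Likewise $b_j$ is adjacent to the last vertex of each path in a column $j'\ge j$.

Layer $0$ consists of the $a_i$, and layer $r+1$ of the $b_j$. For $1\le\ell\le r$, layer $\ell$ consists of the $\ell$-th vertices of the paths. A *flip* selects some pairs of layers, possibly equal, and complements the adjacency between the layers of each selected pair.

The *comparability grid of order $n$* has vertex set $\{1,\dots,n\}^2$. Distinct vertices $(i,j)$ and $(i',j')$ are adjacent when $(i-i')(j-j')\ge0$.

**Theorem 11** ([13]). *A class is monadically dependent if and only if for every $r\ge1$ there is an $n$ such that the class excludes, as induced subgraphs, the comparability grid of order $n$ and all flipped star, clique and half-graph $r$-crossings of order $n$.*

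For each $r$ there are finitely many flips, and each obstruction contains the smaller ones of its type as induced subgraphs. Hence a hereditary independent class contains all comparability grids, or it contains the $r$-crossings of all orders for one $r$, one kind and one flip. Our reductions depend on the class only through this finite information.

**Merge sequences.** A *merge sequence* of $G=(V,E)$ [15] is a sequence $(\mathcal P_1,Z_1),\dots,(\mathcal P_L,Z_L)$ with three properties.

- The $\mathcal P_i$ are successively coarser partitions of $V$, starting with the singletons and ending with one part.
- The $Z_i$ are sets of vertex pairs with $Z_1\subseteq\dots\subseteq Z_L$.
- For any two parts of $\mathcal P_i$, possibly equal, the pairs between them that lie outside $Z_i$ are all edges or all non-edges.

Its *radius-$\rho$ width* is the maximum, over $i<L$, of the number of parts of $\mathcal P_i$ that meet one ball of radius $\rho$ in the graph $(V,Z_{i+1})$.

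**Theorem 12** ([12]). *Let $\mathcal G$ be monadically dependent, $\rho\in\mathbb N$ and $\varepsilon>0$. For an $n$-vertex graph in $\mathcal G$, a merge sequence of radius-$\rho$ width $O(n^\varepsilon)$ can be computed in time $O(n^4)$. The hidden constants depend on $\mathcal G$, $\rho$ and $\varepsilon$.*

The running time in [12] is nearly cubic. We only need that its exponent is an absolute constant.

## 3 Connectors

We begin with a toy example. Suppose we can switch $m$ disjoint sets of host edges on and off independently. Take the alternating sum of $\hom(F,\cdot)$ over all $2^m$ settings. A map survives only if it uses an edge of every set. If $F$ has $m$ edges, a surviving map uses nothing else.

In clique crossings and comparability grids we cannot switch edge sets independently. For instance, a vertex that joins a clique becomes adjacent to all of its members. The next definition captures what we can do instead.

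**Definition 13.** Let $J$ be a finite set with a distinguished *centre*. A *connector* on $J$ is an integer-valued function $\lambda$ on the graphs with vertex set $J$, such that the function
$$\widehat\lambda(K)=\sum_{Y\supseteq K}\lambda(Y)$$
takes values in $\{0,1\}$, vanishes on disconnected graphs, and equals $1$ on the spanning star at the centre. The graphs $Y$ with $\lambda(Y)\neq0$ are the *states* of $\lambda$.

**Lemma 14.** *Let $J=\{0,\dots,d\}$ have centre $0$. Each of the following is a connector, with $\lambda=0$ on all graphs not listed.*

1. *The star connector: for $\sigma\subseteq\{1,\dots,d\}$, the graph with edges $\{0i:i\in\sigma\}$ has weight $(-1)^{d-|\sigma|}$.*
2. *The threshold connector: for $\sigma\subseteq\{1,\dots,d\}$, the graph with edges $\{hi:h<i,\ i\in\sigma\}$ has weight $(-1)^{d-|\sigma|}$.*
3. *The partition connector: for a partition $\beta$ of $J$, the union of the cliques on its blocks has weight $(-1)^{|\beta|-1}(|\beta|-1)!$.*

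*Proof.* In case 1, inclusion–exclusion shows that $\widehat\lambda(K)$ is $1$ for the spanning star at $0$ and is $0$ otherwise.

In case 2, it shows that $\widehat\lambda(K)$ is $1$ if every $i\ge1$ has a smaller neighbour in $K$, and $0$ otherwise. This condition implies connectivity and holds for the star.

In case 3, the weight is the Möbius function $\mu(\beta,\{J\})$ of the partition lattice. We sum it over all $\beta$ that coarsen the partition of $K$ into components. Hence $\widehat\lambda(K)=[K\text{ is connected}]$. ∎

The edgeless graph is a state of all three connectors, and for $d=1$ they coincide.

### 3.1 Switching Hosts Inside a Hereditary Class

Fix $r\ge1$ and a bipartite graph $Q$ with sides $U,W$ and no isolated vertices. We call the vertices of $Q^r$ *sites*. An edge $e=uw$ with $u\in U$ gives the path $u,e_1,\dots,e_r,w$ in $Q^r$. The *junctions* are the following sets of sites:

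- for each $v\in V(Q)$, the set $J_v$ consisting of $v$ and its neighbours in $Q^r$, with centre $v$;
- for each $e\in E(Q)$ and $1\le i<r$, the set $\{e_i,e_{i+1}\}$, with centre $e_i$.

Two distinct sites lie in at most one common junction. The stars at the centres of the junctions partition $E(Q^r)$, so
$$\sum_J(|J|-1)=|E(Q^r)|. \tag{1}$$

Given a $Q$-instance $B$, define a vertex set $V_B$. It contains a *branch vertex* $(v,x)$ for each $v\in V(Q)$ and $x\in X_v$. It also contains a *path vertex* $(e_i,(x,y))$ for each $e\in E(Q)$, each $1\le i\le r$ and each $(x,y)\in R_e$. The first component of $p\in V_B$ is its site, written $\mathrm{st}(p)$.

A vertex whose site lies in a junction $J$ has a *value at $J$*. At $J_v$, this is the element of $X_v$ occurring in its second component. At $\{e_i,e_{i+1}\}$, it is the pair $(x,y)$. Two vertices *meet at $J$* if their sites are distinct members of $J$ and their values at $J$ are equal.

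Once each junction has a connector, a *setting* $Y=(Y_J)$ chooses one state for each junction. The setting in which all states are edgeless is denoted $\emptyset$.

**Lemma 15 (Switching lemma).** *For every hereditary independent class $\mathcal G$ there is an $r\ge1$ with the following property. Given $Q$ as above, one can compute a connector $\lambda_J$ and a sign $s_J\in\{-1,1\}$ for each junction. Given also a $Q$-instance $B$ and a setting $Y$, one can construct, in time $f(Q)|B|^2$ for a computable $f$, a graph $G_Y\in\mathcal G$ on $V_B$. Its adjacency function $E_Y$ satisfies, for all $p,q\in V_B$,*
$$E_Y(p,q)=E_\emptyset(p,q)+\sum_J s_J\,[p,q\text{ meet at }J]\,[\mathrm{st}(p)\,\mathrm{st}(q)\in E(Y_J)]. \tag{2}$$

*Proof.* We distinguish cases according to the obstruction that $\mathcal G$ contains. In each case we map $V_B$ injectively into an obstruction of large order, and let $G_Y$ be the induced subgraph on the image. Then $G_Y\in\mathcal G$, since $\mathcal G$ is hereditary.

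For crossings, it suffices to obtain (2) with all $s_J=1$ in the *unflipped* crossing, provided two conditions hold. First, the layer of each vertex must depend only on its site. Second, all pairs that can be switched at a given junction $J$ must lie in one fixed pair of layers. The flip then changes $E_\emptyset$, and it changes $s_J$ to $-1$ exactly when that pair of layers is selected. Both conditions will be evident from the placements.

In all three crossings we treat path vertices in the same way. For $e\in E(Q)$ and $(x,y)\in R_e$, consider the sequence
$$(e_1,(x,y)),\ \dots,\ (e_r,(x,y)).$$
Cut it between positions $i$ and $i+1$ whenever the state of $\{e_i,e_{i+1}\}$ is edgeless, and call the pieces *segments*. We place each segment on its own path of the crossing, with site $e_i$ in layer $i$. This gives the terms of (2) for the junctions $\{e_i,e_{i+1}\}$.

It remains to choose a row and a column for each segment. We describe the rows, using $U$ and $e_1$. Columns are chosen symmetrically, using $W$ and $e_r$. A *fresh* row is one used for nothing else.

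*Case 1: star crossings.* Use star connectors. Give each branch vertex $(u,x)$ with $u\in U$ its own row, and place it at the root of that row. A segment containing $(e_1,(x,y))$, where $e=uw$, gets the row of $(u,x)$ if $ue_1$ is an edge of $Y_{J_u}$. All other segments get fresh rows.

Two segments with the same row and column have the same $u,x,w,y$, and both contain $e_1$. So they are equal, and distinct segments do lie on distinct paths. The vertex $(u,x)$ is adjacent exactly to those vertices that meet it at $J_u$ and whose site is adjacent to $u$ in $Y_{J_u}$. This proves (2).

*Case 2: half-graph crossings.* Use star connectors again. List the branch vertices with sites in $U$ in a fixed order, and insert the segments into this list. A segment containing $(e_1,(x,y))$, where $e=uw$, goes after $(u,x)$ if $ue_1$ is an edge of $Y_{J_u}$, and before $(u,x)$ otherwise. In both cases no other branch vertex lies between the two. The remaining segments go anywhere.

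The row of each object is its position in the list, and branch vertices are placed at the roots of their rows. Distinct segments have distinct rows. Now $(u',x')$ is adjacent to $(e_1,(x,y))$ in exactly two situations: it precedes $(u,x)$ in the fixed order, or it equals $(u,x)$ and $ue_1$ is an edge of $Y_{J_u}$. Only the second depends on $Y$, which proves (2).

*Case 3: clique crossings.* Use partition connectors, and leave the roots of the crossing unused. Reserve one row for each triple $(u,x,S)$, where $u\in U$, $x\in X_u$, and $S$ is a block of the partition chosen at $J_u$.

Place $(u,x)$ at the first vertex of a path. This path has a fresh column and has row $(u,x,S)$, where $S$ is the block containing $u$. A segment containing $(e_1,(x,y))$, where $e=uw$, gets row $(u,x,S)$, where $S$ is the block containing $e_1$. All other segments get fresh rows. Symmetrically, a branch vertex with site in $W$ is placed at the last vertex of a path with a fresh row. As in Case 1, distinct objects lie on distinct paths.

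Two placed vertices of layer 1 share a row exactly when they have the same value at some $J_u$ and their sites lie in one block. If their sites are equal, this does not depend on $Y$. If their sites differ, it is the term of (2) for $J_u$. The same holds for columns and layer $r$. This also covers $r=1$, since distinct vertices then never share both a row and a column.

*Case 4: comparability grids.* Take $r=1$, threshold connectors, and all $s_J=1$. Fix linear orders on $U$, on $W$, and on each $X_v$ and $R_e$. Number $J_v$ by giving $v$ the number $0$ and numbering the edges at $v$ in the order of their other endpoints. Let $\sigma_v$ be the set that defines the state of $J_v$.

The *group* of $(v,x)$ consists of all vertices with value $x$ at $J_v$. We list it as follows. Start with $(v,x)$. For $i=1,2,\dots$, add the vertices of the group with site number $i$, consecutively and in their fixed order. Put them at the end of the list if $i\in\sigma_v$, and at the front otherwise.

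The *horizontal order* on $V_B$ begins with the branch vertices with sites in $W$, in a fixed order. It continues with the groups of $(u,x)$ for $u\in U$, in lexicographic order of $(u,x)$. The *vertical order* is defined in the same way with $U$ and $W$ exchanged. Map each vertex to its pair of ranks. Two vertices are then adjacent exactly when both orders agree on them.

The horizontal order of $p$ and $q$ depends on $Y$ only if they meet at some $J_u$ with $u\in U$. Their vertical order depends on $Y$ only if they meet at some $J_w$ with $w\in W$.

Suppose they meet at $J_u$, and that their sites have numbers $h<i$ respectively. Then $p$ precedes $q$ vertically. Indeed, either $p$ is a branch vertex with site in $U$, or $p$ and $q$ lie in groups belonging to some $w<w'$. Horizontally, $p$ precedes $q$ exactly when $i\in\sigma_u$. So they are adjacent exactly when $hi$ is an edge of $Y_{J_u}$. The case of $J_w$ is symmetric, and (2) follows. ∎

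### 3.2 Hardness via Connectors

**Definition 16.** A motif parameter $\sum_Fa(F)\hom(F,\cdot)$ is *adapted* to a graph $T$ if:

1. $a(F)=0$ whenever $F$ has more edges than $T$;
2. $a(T)\neq0$;
3. $a(F)\,a(T)\ge0$ whenever $F$ has as many vertices and as many edges as $T$.

**Theorem 17 (Reduction theorem).** *Let $\mathcal G$ be hereditary and independent, and let $r$ be given by Lemma 15. Let $Q$ be bipartite without isolated vertices, and let $\Phi=\sum_Fa(F)\hom(F,\cdot)$ be adapted to $Q^r$. Given $Q$, $a$ and a $Q$-instance $B$, one can compute $\mathrm{cp}(Q,B)$ in time $f(Q,a)|B|^2$ from at most $f(Q,a)$ values of $\Phi$. These are values on graphs of $\mathcal G$ with at most $f(Q,a)|B|$ vertices. The function $f$ is computable.*

*Proof.* Take the connectors, signs and hosts of Lemma 15. Put
$$m=|E(Q^r)|,\qquad \lambda(Y)=\prod_J\lambda_J(Y_J),\qquad s=\prod_Js_J^{|J|-1}.$$

A *wiring* is a graph on the sites obtained by choosing, for each junction $J$, a spanning tree $K_J$ on $J$ with $\widehat\lambda_J(K_J)=1$, and taking the union. By (1), every wiring has $m$ edges. By Definition 13, $Q^r$ is a wiring.

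A *labelling* of a graph $F$ is a map $\gamma$ from $V(F)$ to the sites that sends $E(F)$ bijectively onto the edge set of some wiring. Let $n_\gamma(B)$ count the maps $\psi:V(F)\to V_B$ such that $\mathrm{st}\circ\psi=\gamma$ and such that $\psi(g)$ and $\psi(h)$ meet for every $gh\in E(F)$.

**Claim 18.** *If $F$ has at most $m$ edges, then*
$$\sum_Y\lambda(Y)\hom(F,G_Y)=s\sum_\gamma n_\gamma(B),$$
*where $\gamma$ ranges over the labellings of $F$.*

*Proof.* We have
$$\hom(F,G_Y)=\sum_{\psi:V(F)\to V_B}\ \prod_{gh\in E(F)}E_Y(\psi(g),\psi(h)).$$
Substitute (2) and expand. A term is specified by $\psi$ and by the set $A\subseteq E(F)$ of edges that take the second summand. The term vanishes unless the images of the ends of every edge in $A$ meet, necessarily at a unique junction.

Let $K_J$ be the graph on $J$ formed by the site pairs of those edges of $A$ whose ends meet at $J$. The term depends on $Y$ only through $\prod_J[K_J\subseteq Y_J]$. Summing over $Y$ with weights $\lambda(Y)$ turns this factor into $\prod_J\widehat\lambda_J(K_J)$.

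If this product is nonzero, then every $K_J$ is connected. By (1),
$$m\ \ge\ |E(F)|\ \ge\ |A|\ \ge\ \sum_J|E(K_J)|\ \ge\ \sum_J(|J|-1)\ =\ m.$$
So equality holds throughout. Thus $A=E(F)$, distinct edges of $F$ have distinct site pairs, and the $K_J$ are trees forming a wiring. In other words, $\mathrm{st}\circ\psi$ is a labelling and $\psi$ is counted by it. Conversely, every such $\psi$ gives one surviving term. That term contains no factor $E_\emptyset$ and equals $s$. ∎

For $t\ge1$, let $B_t$ be the instance with sets $X_v\times\{1,\dots,t\}$, whose relations are those of $B$ applied to the first coordinates. We call the second coordinates *tags*.

**Claim 19.** *For each labelling $\gamma$ there is an integer $z(\gamma)$ with $|V(Q)|\le z(\gamma)\le2|V(F)|$ such that*
$$n_\gamma(B_t)=t^{z(\gamma)}n_\gamma(B)\qquad\text{for all }t\ge1.$$
*Moreover, $z(\gamma)=|V(Q)|$ exactly when $\gamma$ is bijective. In that case $n_\gamma(B)=\mathrm{cp}(Q,B)$.*

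*Proof.* For $v\in V(Q)$, let $C_v$ consist of $v$ and all sites $e_i$ with $e$ incident to $v$. Every wiring induces a tree on $C_v$: it consists of $K_{J_v}$ with a path attached to each neighbour of $v$. Hence the subgraph $F_v$ of $F$ induced by $\gamma^{-1}(C_v)$ has exactly $|C_v|-1$ edges.

A map counted by $n_\gamma(B_t)$ consists of a map counted by $n_\gamma(B)$ together with a choice of tags. For each $v$, every vertex of $F_v$ receives one tag belonging to $v$. The only constraint is that these tags agree along the edges of $F_v$. So the formula holds with $z(\gamma)$ equal to the total number of components of the graphs $F_v$. Each vertex of $F$ lies in at most two of them, which gives the upper bound on $z(\gamma)$.

No site is isolated in a wiring, so $\gamma$ is surjective. Therefore $F_v$ has at least
$$|V(F_v)|-(|C_v|-1)\ \ge\ 1$$
components. It can be connected only if every site of $C_v$ has exactly one preimage. The sets $C_v$ cover all sites. Hence $z(\gamma)\ge|V(Q)|$, and equality forces $\gamma$ to be bijective.

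Conversely, a bijective labelling is an isomorphism onto a wiring, so every $F_v$ is a tree and $z(\gamma)=|V(Q)|$. In that case $n_\gamma(B)$ counts the choices of one vertex per site whose values agree at every junction, because each $K_J$ is connected. Such a choice consists of one element of each $X_v$, together with the corresponding pair of each $R_e$. There are $\mathrm{cp}(Q,B)$ of them. ∎

Let $G_{Y,t}$ be the hosts that Lemma 15 builds from $B_t$, and put
$$P(t)=\sum_Y\lambda(Y)\,\Phi(G_{Y,t}).$$
By condition 1 of Definition 16, Claim 18 applies to every graph in the support of $a$. By Claim 19, $P$ is a polynomial in $t$. Its degree is at most twice the largest number of vertices of a graph in that support.

The bijective labellings of $F$ are exactly the isomorphisms from $F$ to wirings. So the coefficient of $t^{|V(Q)|}$ in $P$ is
$$s\cdot\mathrm{cp}(Q,B)\cdot\sum_{T\text{ a wiring}}a(T)\,|\mathrm{Aut}(T)|.$$
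All wirings have the same numbers of vertices and edges as $Q^r$, and $Q^r$ is one of them. By conditions 2 and 3, the last sum is nonzero. It can be computed from $Q$ and $a$.

We evaluate $P$ at $t=1,2,\dots$ until it can be interpolated, and then divide. The number of settings and the values of $t$ are bounded in terms of $Q$ and $a$. Since $|V_{B_t}|\le rt^2|B|$, the stated bounds follow. ∎

## 4 Classification for #Sub

In this section we prove Theorems 1, 2, 3 and 5 and Corollary 4. We treat the upper and lower bounds separately.

### 4.1 Upper Bounds

**Lemma 20.** *Let $H$ have $k$ vertices and let $G$ have $n$ vertices. Given a merge sequence of $G$ of length $L$ and radius-$k$ width $w$, one can compute $\hom(H,G)$ in time $2^{O(k^2)}w^k(n+L)^{O(1)}$.*

*Proof.* Assume $n\ge2$, and let $E$ be the adjacency function of $G$. Let $\alpha_i(u,v)=1$ if some edge outside $Z_i$ joins the parts of $\mathcal P_i$ containing $u$ and $v$. Let $\alpha_i(u,v)=0$ otherwise, and put $D_i=E-\alpha_i$.

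Then $D_i(u,v)=0$ unless $u=v$ or $uv\in Z_i$. Moreover, the difference
$$\Delta_i=D_{i+1}-D_i=\alpha_i-\alpha_{i+1}$$
depends only on the parts of $\mathcal P_i$ containing its arguments.

For a connected subgraph $F$ of $H$ and a map $p:V(F)\to\mathcal P_i$, define
$$N_i(F,p)=\sum_{\psi:\ \psi(g)\in p(g)\ \forall g}\ \ \prod_{gh\in E(F)}D_i(\psi(g),\psi(h)).$$
For $i<L$, define $N_i'(F,p)$ in the same way with $D_{i+1}$ in place of $D_i$.

Call $p$ *local* if all its parts meet one ball of radius $k$ in $(V,Z_{i+1})$. There are at most $nw^k$ local maps, and we can list them. Since $F$ is connected, $N_i(F,p)$ and $N_i'(F,p)$ vanish unless $p$ is local.

We compute the nonzero values of $N_i$ for $i=1,\dots,L$. For $i=1$, each value is a single product. Given $N_i$, expanding $D_{i+1}=D_i+\Delta_i$ gives
$$N_i'(F,p)=\sum_{A\subseteq E(F)}\ \prod_{gh\in E(F)\setminus A}\Delta_i(p(g),p(h))\ \prod_{C}N_i(C,p|_{V(C)}),$$
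where $C$ ranges over the components of $(V(F),A)$. We evaluate this for every local $p$. Adding up the values of the maps $p$ that become equal in $\mathcal P_{i+1}$ yields $N_{i+1}$.

Finally, $\alpha_L$ is constant. The same expansion, applied to $H$ and to $E=D_L+\alpha_L$, expresses $\hom(H,G)$ in terms of $N_L$. ∎

Apply Theorem 12 with $\rho=k$ and $\varepsilon=1/k$. Then $w^k\le f(k)n$, so $\#\mathrm{Hom}$ is FPT on every monadically dependent class. By Fact 8, so are $\#\mathrm{Sub}$ and $\#\mathrm{IndSub}$.

### 4.2 Lower Bounds

Let $\mathcal G$ be hereditary and independent, and let $r$ be given by Lemma 15.

**Lemma 21.** *Let $\mathcal F$ be a finite set of graphs with a common number of vertices, each having $|E(T)|$ edges. If $T$ is a quotient of some member of $\mathcal F$, then $\sum_{H\in\mathcal F}\mathrm{sub}(H,\cdot)$ is adapted to $T$.*

*Proof.* Taking a quotient does not increase the number of edges, which gives condition 1. By Fact 8, all contributions to the coefficients of graphs with $|V(T)|$ vertices have the same sign. At least one contribution to the coefficient of $T$ is nonzero. This gives conditions 2 and 3. ∎

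*Proof of Theorem 2.* By Fact 8, it suffices to compute $\hom(H,G)$ for graphs $H$ with at most $m$ edges. An isolated vertex only contributes a factor $|V(G)|$, so assume there are none.

Let $Q=H^1$, which is bipartite, and let $B$ be the instance of Fact 9. The graph $Q^r$ has $k=2(r+1)|E(H)|$ edges and no isolated vertices. It is therefore a quotient of the $k$-matching. By Lemma 21, the number of $k$-matchings is adapted to $Q^r$. Theorem 17 now computes $\mathrm{cp}(Q,B)=\hom(H,G)$, and we may take $c=2(r+1)$. ∎

*Proof of Theorems 1 and 5.* The upper bounds were shown in Section 4.1. Taking $H$ to be a clique in Theorem 2 shows that $\#\mathrm{Match}(\mathcal G)$ is #W[1]-hard. A hereditary class of unbounded induced matching number contains all matchings, which gives the lower bound of Theorem 5. ∎

*Proof of Theorem 3.* We reduce from counting $\ell$-cliques. We may assume that $\ell\ge3$ is odd. Indeed, adding a universal vertex to $G$ increases the number of $(\ell+1)$-cliques by the number of $\ell$-cliques of $G$.

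Let $Q=K_\ell^1$ and $k=|E(Q^r)|$. By Fact 9 and Theorem 17, it suffices to evaluate some parameter adapted to $Q^r$. The graph $Q^r$ is connected and all its degrees are even, so it has a closed Euler trail. Hence it is a quotient of both the path and the cycle with $k$ edges. For problems 1 to 3, apply Lemma 21 to the path, to the cycle, and to the set of all trees with $k$ edges.

For problem 4, let $N=|V(Q^r)|$. Apply Lemma 21 to the set of all graphs with $N$ vertices and $k$ edges. The resulting parameter equals $\sum_m\binom mk\,I_m$, where $I_m$ counts the $N$-vertex induced subgraphs with exactly $m$ edges. ∎

*Proof of Corollary 4.* Arrange the roots of the half-graph 1-crossing on a line, in the order $a_n,\dots,a_1,b_1,\dots,b_n$. Every other vertex is adjacent to an interval of roots containing $a_1$ and $b_1$. So this crossing is convex bipartite, and turning layer 1 into a clique gives an interval graph. Comparability grids are comparability graphs of two-dimensional orders, and hence permutation graphs. By Theorem 11, all three classes are independent, and Theorems 1 and 3 apply.

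Interval graphs and permutation graphs are closed under adding a universal vertex. Let $G$ have $n$ vertices and $\mu_j$ matchings of size $j$. For $0\le i\le n/2$, add $n-2i$ universal vertices to $G$. The result has $\sum_{j\ge i}c_{ij}\mu_j$ perfect matchings, where
$$c_{ij}=\frac{(n-2i)!}{2^{j-i}(j-i)!}.$$
This system is triangular with nonzero diagonal. A polynomial-time algorithm for perfect matchings would therefore compute every $\mu_j$ in polynomial time. ∎

## 5 Classification for #Hom

A monotone class of unbounded treewidth contains subdivided walls, but we do not control their path lengths. We use a result of Thomassen [23, Proposition 3.2], combined with the Excluded Grid Theorem [21].

**Theorem 22** ([21, 23]). *For all $h,q\ge1$, every graph of sufficiently large treewidth has a subgraph obtained from a graph of treewidth at least $h$ by replacing each edge by a path whose length is divisible by $q$.*

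*Proof of Theorem 6.* The upper bounds follow from [10] and Section 4.1. For the lower bound, let $\mathcal H$ have unbounded treewidth, let $\mathcal G$ be independent, and take $r$ from Lemma 15. Let $\mathcal Q$ be the class of bipartite graphs $Q$ without isolated vertices such that $Q^r\in\mathcal H$. This class is computable.

Apply Theorem 22 with $q=2(r+1)$, and discard isolated vertices. The resulting subgraph belongs to $\mathcal H$, since $\mathcal H$ is monotone. It has the form $Q^r$, where $Q$ arises from a graph of treewidth at least $h$ by replacing each edge by a path of even length. Such a $Q$ is bipartite and has treewidth at least $h$. So $\mathcal Q$ has unbounded treewidth.

The parameter $\hom(Q^r,\cdot)$ is adapted to $Q^r$. Hence Theorem 17 reduces the problem of Theorem 10 for $\mathcal Q$ to $\#\mathrm{Hom}(\mathcal H\to\mathcal G)$. ∎

## 6 Approximate Counting

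Let the vertices of a $d$-degenerate graph $G$ be coloured with $k=|V(H)|$ colours. A copy of $H$ is *colourful* if it uses every colour once. We need two results from [4, Section 7], the second of which is due to Dell, Lapinskas and Meeks [11].

- A colourful copy of $H$ can be detected in time $f(k,d)\,n^{\tau_1(H)}\log n$.
- If colourful *induced* copies can be detected in time $T$, then the number of induced copies can be approximated within $1\pm\varepsilon$, with probability at least $2/3$, in time $\varepsilon^{-2}k^{2k}n^{o(1)}T$.

Theorem 7 follows from these and the next lemma, which uses the random separation method of Cai, Chan and Chan [5].

**Lemma 23.** *Detecting a colourful induced copy of $H$ in $G$ reduces, in time $f(k,d)\,n\log n$, to $f(k,d)\log n$ tests for a colourful copy of $H$ in induced subgraphs of $G$.*

*Proof.* Orient $G$ with out-degrees at most $d$. By [18], we can construct a family $\mathcal A$ of $f(k,d)\log n$ vertex sets with the following property. For all disjoint $S,S'$ with $|S|+|S'|\le k+kd$, some member of $\mathcal A$ contains $S$ and avoids $S'$.

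Consider each $A\in\mathcal A$ and each tuple $(d_1,\dots,d_k)$ of nonnegative integers with sum $|E(H)|$. Keep a vertex of colour $i$ if it lies in $A$ and has exactly $d_i$ out-neighbours in $A$. Test the kept vertices for a colourful copy of $H$.

Suppose a test finds a copy. Its vertex set spans at most $\sum_id_i=|E(H)|$ edges of $G$, so the copy is induced.

Conversely, let $S$ induce a colourful copy, and let $S'$ be the set of out-neighbours of $S$ outside $S$. Choose $A\in\mathcal A$ containing $S$ and avoiding $S'$. Let $d_i$ be the out-degree in $G[S]$ of the vertex of colour $i$. These numbers sum to $|E(H)|$, and the corresponding test keeps all of $S$. ∎
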